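\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Confdim}{Confdim}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof#1:} }
\newcommand{\ep}{\hfill$\Box$\medskip}

\begin{document}
\title{Sphere Packing of Amenable and Hyperbolic Groups:\\ Sharp Criteria}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $d\ge3$. We prove that a Cayley graph of an infinite amenable group has a quasi-sphere packing in $\R^d$ exactly when the group has growth degree less than $d$ or is virtually $\Z^d$. For a hyperbolic group, a packing forces the conformal dimension of the boundary to be less than $d$. This condition is also sufficient unless the boundary has topological dimension $d-1$, and we show that the exception is real. For coarse packings there is no exception. As a by-product, conformal dimension is monotone under coarse embeddings of hyperbolic groups.
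\end{abstract}

\section{Introduction}

A {\it quasi-sphere packing} of a graph $G=(V,E)$ in $\R^d$ is a family $(P_v:v\in V)$ of disjoint bounded domains whose closures meet exactly along the edges of $G$. The domains must have a bounded ratio of outer to inner radius, and must be uniformly {\it fat} in the sense of \cite{sch}: for some $\tau>0$,
$$\vol(P_v\cap B(x,r))\ge\tau r^d\qquad(x\in\overline{P_v},\ r\le\diam P_v).$$
Round balls qualify; see also Remark 1. The starting point of this paper is the following obstruction.

\begin{thm}[Benjamini and Schramm \cite{bs}]\label{bs}
A $d$-nonparabolic graph of bounded degree on which every $d$-harmonic function of finite $d$-energy is constant cannot be quasi-sphere packed in $\R^d$.
\end{thm}

This excludes $\Z^{d+1}$ and the co-compact lattices of $\HH^{d+1}$. Is there a condition that is both necessary and sufficient, at least for groups of these two kinds?

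For amenable groups, the work of Benjamini and Curien \cite{bc} and of Lee \cite{lee} on limits of packings leads to the necessary condition that the growth degree be at most $d$; see also Tessera \cite{te}. For hyperbolic groups, Theorem~\ref{bs} and its extension by Pansu \cite{pa16} bound the exponent at which $\ell^p$-cohomology appears. That exponent can be smaller than the conformal dimension of the boundary \cite{bp}. In the other direction, the embedding theorems of Assouad \cite{as}, Krauthgamer and Lee \cite{kl}, and Bonk and Schramm \cite{bos} lead to packings, but not in the optimal dimension. We close the gap from both sides. Here are two sample consequences.

\begin{thm}\label{ex}
The discrete Heisenberg group can be quasi-sphere packed in $\R^5$ but not in $\R^4$. A co-compact lattice of the complex hyperbolic space of complex dimension $n\ge2$ can be quasi-sphere packed in $\R^{2n+1}$ but not in $\R^{2n}$.
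\end{thm}

\noindent These follow from our main result. We write $\Confdim$ for Ahlfors regular conformal dimension and $\dim$ for topological dimension.

\begin{thm}\label{main}
Let $d\ge3$, and let $G$ be a Cayley graph of an infinite finitely generated group $\Gamma$.
\begin{enumerate}
\item[(a)] Suppose $\Gamma$ is amenable. Then $G$ has a quasi-sphere packing in $\R^d$ if and only if $\Gamma$ has polynomial growth of degree less than $d$ or is virtually $\Z^d$.
\item[(b)] Suppose $\Gamma$ is non-elementary hyperbolic. If $G$ has a quasi-sphere packing in $\R^d$, then $\Confdim\partial\Gamma<d$. The converse holds if $\dim\partial\Gamma\ne d-1$.
\end{enumerate}
\end{thm}

One would like to drop the last hypothesis. This is impossible.

\begin{thm}\label{exc}
For every $d\ge3$ there is a hyperbolic group with $\dim\partial\Gamma=d-1$ and $\Confdim\partial\Gamma<d$ whose Cayley graphs have no quasi-sphere packing in $\R^d$.
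\end{thm}

The new obstruction is topological, and it disappears when tangency is relaxed. Following Lee \cite{lee}, a {\it coarse packing} of $G$ is a family of round balls $B_v$, of radii $r_v$, that cover each point a bounded number of times and satisfy $\dist(B_u,B_v)\le C\min(r_u,r_v)$ for every edge $uv$.

\begin{thm}\label{coarse}
Let $d\ge2$. A Cayley graph of a non-elementary hyperbolic group has a coarse packing in $\R^d$ if and only if $\Confdim\partial\Gamma<d$. A Cayley graph of an infinite amenable group has one if and only if the condition of Theorem~\ref{main}(a) holds.
\end{thm}

Pansu \cite{pa16} expected that conformal dimension could replace the cohomological exponent in his monotonicity theorem. For coarse embeddings, special cases were obtained by Hume, Mackay and Tessera \cite{hmt} and by Hume and Mackay \cite{hm}. Our argument gives the general case.

\begin{cor}\label{mono}
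Let $\Gamma,\Gamma'$ be non-elementary hyperbolic groups, with $\Gamma'$ not virtually free. If there is a regular map $\Gamma\to\Gamma'$, for instance a coarse embedding, then $\Confdim\partial\Gamma\le\Confdim\partial\Gamma'$.
\end{cor}

Section 2 fixes terminology. Sections 3 and 4 prove the necessary conditions. Sections 5 and 6 construct the packings and complete the proofs, except for that of Theorem~\ref{exc}, which occupies Section 7. Open problems come last.

\medskip\noindent{\bf Remarks:}

\medskip\noindent
1) In \cite{bs} only the bound on the ratio of radii is written down. Fatness is used in the volume estimate there, and some such condition is needed. Indeed, for $d\ge3$ place balls of radius $2^{-j-3}$ at the points $2^{-j}e_1$. For each edge $ij$ with $i<j$, attach to the $i$-th ball a thin tentacle that reaches the $j$-th along a semicircle, using a different half-plane bounded by the axis for each edge. This realizes every connected locally finite graph, with a bounded ratio of radii.

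\medskip\noindent
2) Whenever Theorem~\ref{main} gives a packing, a subdivision of $G$ with boundedly many vertices on each edge is the contacts graph of a packing of {\it round} balls in $\R^d$.

\medskip\noindent
3) For the groups it treats, Theorem~\ref{main} contains Theorem~\ref{bs}. Groups of growth degree at most $d$ are $d$-parabolic, and hyperbolic groups with $\Confdim\partial\Gamma<d$ carry non-constant $d$-harmonic functions of finite energy \cite{bp}. Theorem~\ref{bs} says nothing about the Heisenberg group in $\R^4$. On the other hand, we do not treat other graphs, such as the product of a tree and $\Z$.

\section{Notations and Terminology}

Graphs are infinite, connected, simple and of bounded degree. Balls are closed unless stated otherwise. The letters $c,C$ denote positive constants that may change from line to line and do not depend on location or scale. For a function $f$ on $V$ we put $|\nabla f|(v)=\sum_{u\sim v}|f(u)-f(v)|$.

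A map between graphs is {\it regular} \cite{bst} if, for some $s$, neighbours have images at distance at most $s$ and each vertex has at most $s$ preimages. Quasi-isometries and coarse embeddings are regular.

\medskip\noindent{\bf Definition.} A {\it $p$-layout} of $G$ in a metric space $Y$ is a family of sets $P_v\subset Y$, with diameters $\delta_v\in(0,\infty)$, such that $P_u\cap P_v\neq\emptyset$ for every edge $uv$, and such that for some $A$ and every ball $B$ of radius $t$,
\begin{equation}\label{lay}
\sum_{v:\,P_v\cap B\ne\emptyset}\min(\delta_v,t)^p\le At^p .
\end{equation}
If $Y$ is bounded, it follows that $\sum_v\delta_v^p<\infty$.

\medskip
The chordal metric on $S^d=\R^d\cup\{\infty\}$ is $\chi(x,x')=|x-x'|/(\langle x\rangle\langle x'\rangle)$, where $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\chi(x,\infty)=1/\langle x\rangle$.

\begin{lem}\label{layouts}
\begin{enumerate}
\item[(i)] A quasi-sphere packing or a coarse packing in $\R^d$ yields a $d$-layout in $\R^d$.
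\item[(ii)] If $(P_v)$ is a $p$-layout of $G$ and $\Phi:H\to G$ is regular with constant $s$, then the sets $P'_w=\bigcup\{P_v:\dist(v,\Phi w)\le s\}$ form a $p$-layout of $H$.
\item[(iii)] A $d$-layout in $\R^d$ is also a $d$-layout in $(S^d,\chi)$.
\end{enumerate}
\end{lem}

\pf{} (i) A fat set whose closure meets $B(y,t)$ occupies volume at least $\tau\min(\delta_v,t)^d$ in $B(y,2t)$. So the closures of a quasi-sphere packing satisfy \eqref{lay}, and so do the balls of a coarse packing. In the latter case, for each edge adjoin to the smaller ball the nearest point of the larger one. Diameters change by a bounded factor, and each new term in \eqref{lay} can be charged to a larger neighbour.

(ii) The sets making up $P'_w$ are linked by intersections. Hence, if $P'_w$ meets $B(y,t)$, then $\min(\diam P'_w,t)$ is at most the sum of $\min(\delta_v,t)$ over those of them that meet $B(y,2t)$. This sum has boundedly many terms, and each $v$ is used boundedly often.

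(iii) Put $n_v=\inf_{P_v}\langle x\rangle$. The chordal diameter $\hat\delta_v$ of $P_v$ is at most $2\min(\delta_v,n_v)/n_v^2$. Applying \eqref{lay} to each dyadic range of $n_v$ gives $\sum_{n_v\ge T}\hat\delta_v^d\le CT^{-d}$. Let $B$ be a chordal ball with centre $y$ and radius $r$.

If $r\ge1/(4\langle y\rangle)$, then $\langle x\rangle\ge2T$ on $B$, where $T=1/(10r)$. The sets with $n_v\ge T$ contribute at most $Cr^d$. Any other set meeting $B$ meets $B(0,T)$ and has $\delta_v\ge T$, so there are boundedly many of them.

If $r<1/(4\langle y\rangle)$, then on the doubled ball $\chi$ is comparable to the Euclidean metric divided by $\langle y\rangle^2$. So $B$ lies in a Euclidean ball of radius $t=Cr\langle y\rangle^2$, and $\min(\hat\delta_v,r)/r\le C\min(\delta_v,t)/t$ for the sets meeting $B$. Now apply \eqref{lay}. \ep

Let $\Gamma$ be non-elementary hyperbolic and $Z=\partial\Gamma$. By definition, $\Confdim Z$ is the infimum of the $Q$ for which some Ahlfors $Q$-regular metric $\rho$ on $Z$ is quasisymmetric to a visual metric. One has $\dim Z\le\Confdim Z$.

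Fix such a $\rho$, with $\diam Z<1$, and parameters $a>1$, $\lambda\ge3$. Let $N_j$, $j\ge0$, be a maximal $a^{-j}$-separated subset of $Z$. The {\it filling} $H$ has vertices $(x,j)$ with $x\in N_j$, and we call $j$ the {\it level}. Two vertices $(x,j)$, $(x',j')$ are adjacent if $|j-j'|\le1$ and $\rho(x,x')\le\lambda(a^{-j}+a^{-j'})$. The graph $H$ has bounded degree and is quasi-isometric to $\Gamma$ \cite{bp,bos}. For $x\in Z$ let $w_j(x)$ be a vertex of level $j$ nearest to $x$. Then $w_0(x),w_1(x),\dots$ is a path in $H$.

For $b=(x_0,i)\in H$, let $\mathcal P_k(b)$ be the family of paths in level $i+k$ that start in $B(x_0,a^{-i})$ and end outside $B(x_0,2a^{-i})$. Put
$$M_{p,k}=\sup_b\ \inf\Big\{\sum_w\omega(w)^p:\ \omega\ge0,\ \sum_{w\in\gamma}\omega(w)\ge1\text{ for all }\gamma\in\mathcal P_k(b)\Big\}.$$

\begin{thm}[Carrasco Piaggio \cite{ca}]\label{carr}
For suitable $a$ and $\lambda$, if $\liminf_kM_{p,k}=0$ then $\Confdim Z<p$.
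\end{thm}

Indeed, \cite{ca} identifies $\Confdim Z$ with the infimum of the exponents having this property, and shows in its Section 3 that the lower limit is positive at the infimum. The path families used there are contained in ours. We fix $a,\lambda$ accordingly.

\section{Layouts and conformal dimension}

The first lemma is a uniform version of the construction by which \cite{bs} shows that the paths converging to one point form a null family.

\begin{lem}\label{pole}
Let $(P_v)$ be a $p$-layout of $G$ in a bounded space $Y$, with $p>1$, and let $o\in V$. There are $C$ and $r_1>r_2>\dots>0$ with the following property. For every $y\in Y$ there is $\phi:V\to[0,\infty)$ such that $\phi(o)=0$, $\|\nabla\phi\|_p\le C$, and $\phi(v)\ge\log N$ whenever $P_v\subset B(y,r_N)$.
\end{lem}

\pf{} Let $r_1=\delta_o/4$. Given $r_n$, only finitely many $u$ have $\delta_u\ge r_n/2$. Choose $r_{n+1}\le r_n/4$ so that $\delta_v>4r_{n+1}$ for all their neighbours $v$.

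Given $y$, put $R(v)=\sup_{x\in P_v}\dist(x,y)\ge\delta_v/2$ and $\phi_n(v)=\min(1,(2-R(v)/r_n)_+)$. Then $\phi_n(o)=0$. Suppose $\phi_n$ differs at the ends of an edge $uv$, with $R(v)\le R(u)$. Then $R(v)<2r_n$, $R(u)>r_n$ and $R(u)\le R(v)+\delta_u$. So $P_u$ meets $B(y,2r_n)$, and $|\phi_n(u)-\phi_n(v)|\le\min(1,\delta_u/r_n)$. By \eqref{lay}, $\|\nabla\phi_n\|_p\le C$.

If $\phi_m$ also differed on this edge for some $m>n$, we would have $\delta_u\ge r_n-2r_m\ge r_n/2$ and $\delta_v<4r_m\le4r_{n+1}$, which was excluded. So the functions $\phi_n$ vary on disjoint sets of edges, and $\phi=\sum_n\phi_n/n$ has the required properties. \ep

We shall also use an averaging estimate. Let $A_0,A_1,\dots$ be random sets of vertices with $\Pr(w\in A_j)\le K\vartheta^j$ for all $w$ and $j$, where $\vartheta<1$. Then for every $g\ge0$,
\begin{equation}\label{avg}
\mathbb E\sum_j\sup_{A_j}g\le\sum_j\Big(\mathbb E\sum_{w\in A_j}g(w)^p\Big)^{1/p}\le C(K,\vartheta,p)\,\|g\|_p .
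\end{equation}

\begin{thm}\label{hyp}
Let $p>1$. If a Cayley graph $G$ of a non-elementary hyperbolic group $\Gamma$ has a $p$-layout in a bounded metric space, then $\Confdim\partial\Gamma<p$.
\end{thm}

\pf{} Let $\Phi:H\to G$ be a quasi-isometry, regular with constant $s$. For $b=(x_0,i)$, the translate $\Phi_b=\Phi(b)^{-1}\Phi$ has the same constants and sends $b$ to the identity $o$. On level $i+k$ define
$$\omega_b(w)=\sum_{v:\,\dist(v,\Phi_bw)\le s}\delta_v .$$
Vertices of this level are at distance at least $k$ from $b$. Therefore
$$\sum_w\omega_b(w)^p\le C\sum_{v:\,\dist(o,v)\ge ck-C}\delta_v^p,$$
which tends to $0$ as $k\to\infty$, uniformly in $b$. By Theorem~\ref{carr}, it suffices to bound $\sum_{w\in\gamma}\omega_b(w)$ from below, uniformly over all $b$, all large $k$ and all $\gamma\in\mathcal P_k(b)$.

Suppose this sum is less than the number $r_N$ of Lemma~\ref{pole}. The sets $P_{\Phi_bw}$, $w\in\gamma$, are linked by sets whose diameters are counted in the sum, so they all lie in one ball $B(y,r_N)$. Take $\phi$ for this $y$ and put $\psi=\phi\circ\Phi_b$. Then $\psi(b)=0$, $\psi\ge\log N$ on $\gamma$, and $\|\nabla\psi\|_p\le C$.

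Let $t$ be uniform in $[1,2]$, and let $x(t)$ be the first point of $\gamma$ at distance at least $ta^{-i}$ from $x_0$. Its distance from $x_0$ is within $2\lambda a^{-i-k}$ of $ta^{-i}$. Consequently, for $0\le j\le k$, the vertex $w_{i+j}(x(t))$ takes any given value with probability at most $Ca^{-j}$. These vertices form a path that ends on $\gamma$ and, for large $k$, starts at $b$ or at a neighbour of $b$. By \eqref{avg},
$$\log N\le\mathbb E\sum_{j=0}^k|\nabla\psi|\big(w_{i+j}(x(t))\big)\le C,$$
where $C$ does not depend on $b,k,\gamma$ or $N$. So for a fixed $N>e^C$, the sum is always at least $r_N$. \ep

\pf{ of Corollary~\ref{mono}} Since $\Gamma'$ is not virtually free, $Z'=\partial\Gamma'$ has dimension at least $1$. Let $p>\Confdim Z'\ge1$, and give $Z'$ an Ahlfors $Q$-regular metric as in Section 2, with $Q<p$. The sets
$$B(x,2\lambda a^{-j})\times[a^{-j-1},a^{-j}]\subset Z'\times[0,1]$$
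form a $p$-layout of its filling. Indeed, a ball of radius $t$ meets boundedly many of them with $a^{-j}>t$, and at most $C(ta^j)^Q$ of each level with $a^{-j}\le t$. Lemma~\ref{layouts}(ii) and Theorem~\ref{hyp} give $\Confdim\partial\Gamma<p$. \ep

\section{Layouts of amenable groups}

The first assertion below is essentially known \cite{bc,lee}. We include a short proof, based on the separator argument of \cite{mttv}. The second assertion was known for regular maps, in which all sets have the same size \cite{cp}; see also \cite{ins}. The point of our proof is to find a large region in which the sizes are comparable. We then use Semmes' observation that Pansu's differentiation theorem obstructs embeddings.

\begin{thm}\label{amen}
Let $d\ge2$. If a Cayley graph of an amenable group $\Gamma$ has a $d$-layout in $\R^d$, then $\Gamma$ has polynomial growth of degree at most $d$. If the degree equals $d$, then $\Gamma$ is virtually $\Z^d$.
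\end{thm}

\pf{} Write $B_r$ for the ball of radius $r$ about the identity, and choose $z_v\in P_v$. By \eqref{lay}, at most $A$ of these points coincide. So for a finite $F\subset V$ and an integer $A<m\le|F|$, there is a ball $B(y,t)$ of least radius $t>0$ containing at least $m$ of the points $z_v$, $v\in F$. Every ball of radius $t/2$ contains fewer than $m$ of them. Hence $B(y,3t)$ contains at most $Cm$.

\medskip\noindent{\it Growth.}
Choose $s$ uniformly in $[t,2t]$, and let $S=\{v\in F:|z_v-y|\le s\}$. An edge between $S$ and $F\setminus S$ has an end $v$ for which $P_v$ meets both $B(y,s)$ and its complement. This has probability at most $\min(1,\delta_v/t)$, and requires $P_v$ to meet $B(y,2t)$. At most $Cm$ vertices of $F$ satisfy that requirement. By H\"older's inequality and \eqref{lay}, some $s$ gives at most $Cm^{1-1/d}$ such edges.

Remove $S$, which has between $m$ and $Cm$ vertices, and repeat. This partitions $F$ into parts of size at most $Cm$, with at most $C|F|m^{-1/d}$ edges between parts. Take for $F$ a F\o lner set whose edge boundary satisfies $|\partial F|\le m^{-1/d}|F|$. Then some part $S$ has $|\partial S|\le Cm^{-1/d}|S|$.

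By the inequality of Coulhon and Saloff-Coste \cite{csc}, $|B_r|\ge2|S|$ implies $|\partial S|\ge|S|/(2r)$. Hence $|B_r|\le Cm$ for $r\le cm^{1/d}$, and so $|B_r|\le Cr^d$. By Gromov's theorem \cite{gr}, $\Gamma$ is virtually nilpotent.

\medskip\noindent{\it The critical degree.}
Suppose now that $|B_r|$ is comparable to $r^d$. We use the Poincar\'e inequality
$$\sum_{B_r}|f-f_{B_r}|\le Cr\sum_{B_{3r}}|\nabla f|,$$
where $f_{B_r}$ is the mean \cite{csc}, and its consequence \cite[Theorem 3.2]{hk}
\begin{equation}\label{haj}
|f(u)-f(v)|\le C\dist(u,v)\big(M|\nabla f|(u)+M|\nabla f|(v)\big).
\end{equation}
Here $M$ is the Hardy--Littlewood maximal operator, which is bounded on $\ell^d$.

Take $F=B_R$ with $R$ large, and $m=\lceil|B_R|/2\rceil$. Some ball of radius $t/4$ contains at least $c|B_R|$ of the points, while its double contains fewer than half of them. Apply a similarity, which preserves \eqref{lay}, to make this ball $B(0,1)$.

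If $\pi$ is a fixed Lipschitz function supported in $B(0,n)$, then on every edge $uv$,
$$|\pi(z_u)-\pi(z_v)|\le C(\omega_n(u)+\omega_n(v)).$$
Here $\omega_n(v)=\min(\delta_v,1)$ if $P_v$ meets $B(0,n)$, and $\omega_n(v)=0$ otherwise. By \eqref{lay}, $\|\omega_n\|_d\le C(n)$.

First take $\pi=1$ on $B(0,1)$ and $\pi=0$ off $B(0,2)$. The Poincar\'e inequality gives $\sum_{B_{4R}}\omega_2\ge cR^{d-1}$. For small $c'$, the vertices with $\omega_2<c'/R$ contribute at most half of this. By H\"older's inequality, at least $cR^d$ vertices of $B_{4R}$ have $\omega_2\ge c'/R$. All but boundedly many of them have $\delta_v<1$, and thus $z_v\in B(0,3)$.

Next take $\pi:\R^d\to\R^d$ equal to the identity on $B(0,3)$ and to $0$ off $B(0,4)$, and put $f(v)=\pi(z_v)$. At most $CR^d/\Lambda^d$ vertices have $M|\nabla f|>\Lambda/R$. Discard them, with $\Lambda$ a large constant. We are left with a set $S_R\subset B_{4R}$ of at least $cR^d$ vertices. On it $\delta_v\ge c'/R$, and by \eqref{haj} the map $z$ is $(C/R)$-Lipschitz. By \eqref{lay}, a ball of radius $1/R$ contains $z_v$ for boundedly many $v\in S_R$. So the $(1/R)$-neighbourhood of $z(S_R)$ has volume at least $c$.

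As $R\to\infty$, the spaces $(\Gamma,\dist/R)$ converge to a Carnot group $N$ of Hausdorff dimension $d$, which is abelian only if $\Gamma$ is virtually abelian \cite{pa83}. Along a subsequence, $S_R$ converges to a compact set $K\subset N$, the maps $z$ converge to a Lipschitz map $g:K\to\R^d$, and $z(S_R)\to g(K)$ in the Hausdorff metric. Thus $\vol g(K)\ge c$.

Extend $g$ to a Lipschitz map on $N$. By \cite{pa89}, it is differentiable almost everywhere, and its differentials are homomorphisms $N\to\R^d$. Suppose $N$ is not abelian. Then $N/[N,N]$ has dimension less than $d$, so $\vol g(B(x,r))=o(r^d)$ at each point of differentiability. The other points form a set of zero $d$-dimensional Hausdorff measure, whose image is null. The $5r$-covering lemma now gives $\vol g(K)=0$, a contradiction. \ep

\section{H\"older maps into $\R^d$}

We now show that a space of dimension $Q<d$ can be mapped into $\R^d$ without concentrating its measure, and in a way that leaves room for a packing. The construction is a multiscale one in the manner of Assouad \cite{as}. The local lemma was used for related embeddings in \cite{kl,nn}. David \cite{da} obtained maps of a different kind, into a Euclidean space of dimension equal to the Nagata dimension.

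Fix $\theta\in\R^d$ with $1,\theta_1,\dots,\theta_d$ linearly independent over $\mathbb Q$. Let $\Sigma_0=\theta+\Z^d$, and let $\Sigma_1$ be the union of the lines through $\Sigma_0$ parallel to the axes.

\begin{thm}\label{emb}
Let $d\ge2$, $0<Q<d$ and $Q/d<\alpha<1$. Let $(X,\rho)$ be a compact metric space of diameter at most $1$, with a measure satisfying $\mu(B(x,r))\le Ar^Q$ for all $x,r$. Suppose that for each $\ell\in(0,1]$ there is a finite partition of unity by $(A/\ell)$-Lipschitz functions $\phi_i\ge0$, such that the sets $U_i=\{\phi_i>0\}$ have diameter at most $\ell$ and cover each point at most $n+1$ times.

Then there are $\eps,L,C$, depending only on $d,Q,\alpha,A,n$, with $L\ge2\sqrt d/\eps$, and a map $f:X\to\R^d$ such that:
\begin{enumerate}
\item[(i)] $|f(x)-f(x')|\le C\rho(x,x')^\alpha$;
\item[(ii)] $\mu(f^{-1}B(y,t))\le Ct^{Q/\alpha}$ for all $y$ and $t$;
\item[(iii)] if $\nu\in\{0,1\}$ and $n\le d-1-\nu$, then $\dist(f(X),L^{-k}\Sigma_\nu)\ge\eps L^{-k}$ for all $k\ge0$.
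\end{enumerate}
\end{thm}

\pf{} Put $\beta=Q/\alpha<d$ and $\kappa=2+\sqrt d$. The convex hull of at most $d-\nu$ points of $\Z^d$ misses $\Sigma_\nu$. For $\nu=0$ this is because it lies in a rational hyperplane. For $\nu=1$ the same is true of its projection along each axis. Up to translation by $\Z^d$, only finitely many such hulls have diameter at most $2\kappa$. So we can fix $\eps\in(0,1)$ such that they all have distance at least $3\eps$ from $\Sigma_\nu$.

We choose a large integer $L\ge2\kappa/\eps$, and afterwards a large $K\ge A$. The constants $C_j$ below depend on neither. Put $t_k=L^{-k}$ and $\ell_k=t_k^{1/\alpha}$. We construct maps $f_k:X\to\R^d$ such that
\begin{equation}\label{ind}
f_k\text{ is }(t_k/\ell_k)\text{-Lipschitz},\qquad\mu(f_k^{-1}q)\le Kt_k^\beta\ \text{ for each cube $q$ of the grid }t_k\Z^d .
\end{equation}
Cubes are taken half-open. Start with $f_0=0$.

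Given $f_k$, take the partition of unity for $\ell=\ell_k$. Choose $x_i\in U_i$, and let $p_i\in t_k\Z^d$ be nearest to $f_k(x_i)$. Let the $\xi_i$ be independent and uniform in $B(0,\eps t_k)$, and set
$$f_{k+1}=\sum_i\phi_i\cdot(p_i+\xi_i).$$
For $x\in U_i$, both $p_i$ and $p_i+\xi_i$ are within $\kappa t_k$ of $f_k(x)$. Hence $|f_{k+1}-f_k|\le\kappa t_k$.

If $\rho(x,x')\ge\ell_k$, this gives $|f_{k+1}(x)-f_{k+1}(x')|\le(2\kappa+1)(t_k/\ell_k)\rho(x,x')$. Otherwise write
$$f_{k+1}(x)-f_{k+1}(x')=\sum_i(\phi_i(x)-\phi_i(x'))(p_i+\xi_i-f_k(x)).$$
There are at most $2n+2$ nonzero terms, each of size at most $A(\kappa+1)(t_k/\ell_k)\rho(x,x')$. So $f_{k+1}$ is $(C_1t_k/\ell_k)$-Lipschitz. This gives the first half of \eqref{ind} once $L^{1/\alpha-1}\ge C_1$.

For a cube $q$ of side $t_{k+1}$, let $W_q=\mu(f_{k+1}^{-1}q)$. Only points of
$$X_q=\{x:\dist(f_k(x),q)\le\kappa t_k\}$$
can contribute to it, and $\mu(X_q)\le C_2Kt_k^\beta$. Each $x$ has $\phi_i(x)\ge1/(n+1)$ for some $i$. Conditioning on the other variables gives $\Pr(f_{k+1}(x)\in q)\le C_3L^{-d}$. Therefore, for $L$ large,
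$$\mathbb EW_q\le C_2C_3L^{\beta-d}Kt_{k+1}^\beta\le Kt_{k+1}^\beta/2 .$$
The values $f_{k+1}(x)$ and $f_{k+1}(x')$ are independent when $\rho(x,x')>\ell_k$. So
$$\operatorname{Var}W_q\le\mu(X_q)\,A\ell_k^Q\le C_2AKt_k^{2\beta},$$
and Chebyshev's inequality gives
$$\Pr\big(W_q>Kt_{k+1}^\beta\big)\le4C_2AL^{2\beta}/K .$$

This event depends only on those $\xi_i$ with $\dist(p_i,q)\le2\kappa t_k$. It therefore shares variables with at most $C_4L^d$ other such events. Only finitely many $X_q$ are nonempty. For $K$ large, the Lov\'asz local lemma gives a choice of the $\xi_i$ for which none of the events occurs. This completes the induction.

The limit $f=\lim f_k$ satisfies $|f-f_k|\le2\kappa t_k$. Properties (i) and (ii) follow from \eqref{ind}, by choosing $k$ with $\ell_{k+1}<\rho(x,x')\le\ell_k$ and with $t_{k+1}<t\le t_k$ respectively. For $t>1$, (ii) is trivial.

Finally, $f_{k+1}(x)$ is within $\eps t_k$ of the convex hull of at most $n+1$ points of $t_k\Z^d$, and this hull has diameter at most $2\kappa t_k$. Also $|f-f_{k+1}|\le\eps t_k$. This proves (iii). \ep

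In a doubling space the required partitions of unity exist, with $n$ and $A$ depending only on the doubling constant: normalize bump functions centred on an $(\ell/4)$-net.

For $Z=\partial\Gamma$ with a metric as in Section 2, we may take $n=\dim Z$. Indeed, for a visual metric the Nagata dimension of $Z$ equals $\dim Z$ \cite{bl}, and Nagata dimension is a quasisymmetry invariant \cite{ls}. So for each $\ell$ there is a finite open cover $(U_i)$ of mesh at most $\ell$, multiplicity at most $\dim Z+1$ and Lebesgue number at least $c\ell$. Normalize the functions $\min(c\ell,\dist(\cdot,Z\setminus U_i))$.

\section{Constructing packings in $\R^d$}

The next lemma turns a drawing of bounded congestion into a packing. It is a general position argument of the kind used for thick embeddings since Kolmogorov and Barzdin \cite{kb}.

\begin{lem}\label{route}
Let $d\ge3$. Suppose we are given points $p_v\in\R^d$, numbers $t_v>0$, and for each edge $uv$ a polygonal path from $p_u$ to $p_v$ with at most $K$ segments. Let $T_v$ be the $(t_v/K)$-neighbourhood of the union of the paths of the edges at $v$. Assume that $\diam T_v\le Kt_v$, that each $T_v$ meets at most $K$ others, and that $t_u\le Kt_v$ whenever $T_u$ meets $T_v$.

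Then a subdivision of $G$ with boundedly many vertices on each edge is the contacts graph of a packing of round balls, and $G$ has a quasi-sphere packing in $\R^d$.
\end{lem}

\pf{} Subdivide $G$ at the corners of the paths. Assign each new vertex to an end of its edge, and each old vertex to itself. Let $t_x$ be the number of the vertex to which $x$ is assigned. Call two vertices {\it related} if they are assigned to vertices at distance at most $3$ in the intersection graph of the sets $T_v$, which contains $G$. A vertex $x$ is related to boundedly many others. They lie within $Ct_x$ of it and have comparable numbers.

Move the vertices one at a time, each by at most $t_x/(4K^2)$. Do this so that $x$ is at distance at least $ct_x$ from the affine span of any three or fewer related vertices already moved. Since $d\ge3$, the forbidden positions fill only a small fraction of the available ball when $c$ is small.

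Each new segment on an edge at $v$ still lies in $T_v$, together with its $(t_v/2K)$-neighbourhood. Consider two segments whose neighbourhoods are not kept apart by this fact. Their endpoints are pairwise related, so they span a simplex of diameter at most $Ct$ whose successive heights are at least $ct$. Here $t$ is the number of any one of them. Hence the segments have length at least $ct$, and either they are at distance at least $ct$, or they share an endpoint and make an angle at least $c$.

Fix constants $0<\eta'\ll\eta\ll c$. Put a ball of radius $\eta t_x$ at each vertex $x$. Fill the rest of each segment $xx'$ with a chain of equal tangent balls centred on it, of radius between $\eta't_x/2$ and $\eta't_x$. By the preceding paragraph there are no other contacts. This is the round packing.

Now cut each subdivided edge of $G$ at one point of tangency. Let $P_v$ be the union of the open balls on the side of $v$, together with open balls of radius $\eta''t_v$ about their mutual points of tangency, where $\eta''\ll\eta'$. Each $P_v$ is a connected union of boundedly many balls with radii comparable to $t_v$. So these sets form a quasi-sphere packing of $G$. \ep

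\pf{ of Theorems~\ref{main} and \ref{coarse}} Necessity follows from Lemma~\ref{layouts} and Theorems~\ref{hyp} and \ref{amen}. We prove sufficiency.

\medskip\noindent{\it Amenable groups.}
It is enough to find $z:V\to\R^d$ such that neighbours have images at bounded distance and each unit ball contains boundedly many images. The unit balls about the points $z(v)$ then form a coarse packing. For $d\ge3$, Lemma~\ref{route} applies with $t_v=1$ and straight segments.

If $\Gamma$ is virtually $\Z^d$, take a quasi-isometry. Suppose instead that the growth degree is $D<d$. Let $X_R=B_R\times[0,1]^D$. Give it the maximum of the word metric and the sup metric, divided by $2R$. Let $\mu$ be $(2R)^{-D}$ times the product of counting measure and Lebesgue measure. These spaces are uniformly doubling, so Theorem~\ref{emb} applies with $Q=D$ and constants independent of $R$. With $o$ the identity, put
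$$z_R(v)=(2R)^\alpha\big(f(v,0)-f(o,0)\big).$$
By (i), neighbours have images at bounded distance. The cubes $\{v\}\times[0,1]^D$ for which $z_R(v)$ lies in a given unit ball are all mapped by $f$ into one ball of radius $C(2R)^{-\alpha}$. Each has measure $(2R)^{-D}$, so by (ii) there are boundedly many. A subsequential pointwise limit of the maps $z_R$ is the required $z$.

\medskip\noindent{\it Hyperbolic groups.}
Give $Z=\partial\Gamma$ an Ahlfors $Q$-regular metric with $Q<d$. Apply Theorem~\ref{emb} with $n=\dim Z\le d-1$, and keep the notation $t_k,\ell_k$. Let $v\mapsto(x_v,j_v)$ be a quasi-isometry from $G$ to the filling. Define $k(v)$ by $\ell_{k(v)+1}<a^{-j_v}\le\ell_{k(v)}$, and put $t_v=t_{k(v)}$. Let $p_v$ be a point of $t_v\Sigma_0$ nearest to $f(x_v)$. For neighbours $u,v$ we have $|k(u)-k(v)|\le C$, and (i) gives $|p_u-p_v|\le Ct_v$.

We claim that, for each $k$, a ball of radius $Ct_k$ contains $p_v$ for boundedly many $v$ with $k(v)=k$. The corresponding balls $B(x_v,\ell_k)$ have bounded overlap and measure at least $ct_k^{Q/\alpha}$. They are all mapped by $f$ into one ball of radius $C't_k$. So the claim follows from (ii).

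By (iii) with $\nu=0$, every point of $B(p_v,\eps t_v/2)$ has distance between $\eps t_v/2$ and $Ct_v$ from $f(Z)$. So a given point lies in such balls for only boundedly many values of $k(v)$. By the claim, these balls form a coarse packing.

Finally, suppose $d\ge3$ and $\dim Z\ne d-1$. Then (iii) also holds with $\nu=1$. For an edge $uv$ with $k(u)\le k(v)$, start at $p_u$ and move by straight segments from $t_k\Sigma_0$ to a nearest point of $t_{k+1}\Sigma_0$, for $k=k(u),\dots,k(v)-1$. The $k$-th segment has length at most $\sqrt d\,t_{k+1}\le\eps t_k/2$. Then continue to $p_v$ along at most $d$ segments of $t_v\Sigma_1$.

The resulting path has diameter at most $Ct_v$, and its points have distance between $ct_v$ and $Ct_v$ from $f(Z)$. For large $K$ the same holds for the sets $T_v$. Hence intersecting sets $T_u,T_v$ have comparable $t_u,t_v$, and by the claim each meets boundedly many others. Lemma~\ref{route} gives the packing. \ep

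\pf{ of Theorem~\ref{ex}} The Heisenberg group has growth degree $4$ and is not virtually abelian. The boundary of complex hyperbolic $n$-space is a $(2n-1)$-sphere of conformal dimension $2n$ \cite{pa89b}. Apply Theorem~\ref{main}. \ep

\noindent{\bf Remark:} The case $\dim\partial\Gamma=d-1$ also contains groups that can be packed in $\R^d$, namely the co-compact lattices of $\HH^d$. Apply Lemma~\ref{route} to an orbit in the upper half-space, with $t_v$ the height of $p_v$ and with straight segments.

\section{A topological obstruction}

The group in Theorem~\ref{exc} will have a boundary containing a one-parameter family of $(d-1)$-dimensional sets. A packing would have to stay on one side of almost all of them and still come close to each of them. We begin with the topology that is needed.

Consider the cubical grids in $\R^d$ with rational mesh and rational vertices. For a $(d-1)$-dimensional face $I$ of such a grid, let $U_I$ be the interior of the convex hull of $I$ and the centres of the two adjacent cubes. Let $\mathcal U$ be the countable family of all these sets.

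\begin{lem}\label{top}
Let $d\ge3$, let $X$ be a compact metric space, and let $f:X\to\R^d$ be continuous, with totally disconnected fibres and nowhere dense image. Suppose that for each $U\in\mathcal U$ the set $f^{-1}(U)$ can be partitioned into open sets $O$ such that $U\setminus f(O)$ is connected. Then $\dim X\le d-2$.
\end{lem}

\pf{} Take a fine grid none of whose cube centres lies in $f(X)$. Let $\pi$ be radial projection from the centres onto the $(d-1)$-skeleton. We modify $\pi\circ f$ to a map $r$ into the $(d-2)$-skeleton. Outside the sets $f^{-1}(U_I)$ no change is needed.

Fix $U=U_I$ and put $A=f(X)\cap\partial U$. For a piece $O$, the set $F=f(O)$ is closed in $U$. The set $F\cup A$ is compact and nowhere dense, so it has dimension at most $d-1$. By Alexander duality in $U$, the \v Cech cohomology satisfies
$$H^{d-1}(F\cup A,A)=H_c^{d-1}(F)\cong\tilde H_0(U\setminus F)=0 .$$
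By Hopf's extension theorem \cite[Chapter VIII]{hw}, the map $\pi:A\to\partial I\cong S^{d-2}$ extends to $g_O:F\cup A\to\partial I$.

Only finitely many pieces meet the compact set on which $\pi\circ f$ equals the centre of $I$. On those pieces put $r=g_O\circ f$. On the others, follow $\pi\circ f$ by radial projection from the centre of $I$ to $\partial I$. These definitions agree with $\pi\circ f$ on $f^{-1}(\partial U)$, so $r$ is continuous. It is within $2\sqrt d$ times the mesh of $f$.

Let $\eta>0$. Since the fibres of $f$ are totally disconnected and $X$ is compact, the $f$-preimage of any sufficiently small set is covered by finitely many disjoint open sets of diameter less than $\eta$. Take the grid fine enough, pull back by $r$ a fine open cover of the $(d-2)$-skeleton of multiplicity at most $d-1$, and split its members in this way. We obtain an open cover of $X$ of mesh less than $\eta$ and multiplicity at most $d-1$. \ep

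\pf{ of Theorem~\ref{exc}}

\medskip\noindent{\it Step 1: the group.}
We use a standard construction; compare \cite{mi}. The integral isometries of the form $x_1^2+\dots+x_{d+1}^2-\sqrt2x_0^2$ over $\Z[\sqrt2]$ give a co-compact lattice of $\HH^{d+1}$ that contains a reflection. By residual finiteness, for any $S$ it has a normal subgroup $\Lambda$ of finite index whose nontrivial elements move every point by more than $2S$. The product of two $\Lambda$-conjugates of the reflection lies in $\Lambda$. So their mirrors coincide or are more than $S$ apart.

Let $\Gamma$ be the stabilizer in $\Lambda$ of a component of the complement of these mirrors. It acts co-compactly on the closure of that component, which is convex. So $\Gamma$ is hyperbolic, and its boundary $Z$ is the complement in $S^d$ of disjoint open round balls, which we call {\it holes}. The set $Z$ is Ahlfors regular of dimension less than $d$ \cite{su,tu}, and it contains $(d-1)$-spheres. Thus $\Confdim Z<d$ and $\dim Z=d-1$.

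Put $\infty$ in a hole, and regard that hole as having infinite radius. For large $S$, the Euclidean distance between two holes is at least $10$ times the smaller radius.

\medskip\noindent{\it Step 2: level sets.}
We construct a H\"older function $h$ on $\R^d$ that is constant on each hole. Functions of this kind are used in \cite{bk} to produce $\ell^p$-cohomology.

Let $h_0$ be Lipschitz, equal to $0$ on the unbounded hole and to $1$ on a largest bounded hole, of radius $r_0$. Divide the other holes into classes $k\ge0$, according to whether the radius lies in $(4^{-k-1}r_0,4^{-k}r_0]$. The doubles of the holes of class $k$ are disjoint. They also miss the two chosen holes and all holes of earlier classes.

On the double of each hole $B(x,r)$ of class $k$, define $\psi_k(x+se)=x+2(s-r)_+e$ for unit vectors $e$. Let $\psi_k$ be the identity elsewhere. It is $2$-Lipschitz and moves points by at most $4^{-k}r_0$. So the functions $h_{k+1}=h_k\circ\psi_k$ have Lipschitz constants at most $C2^k$, and $|h_{k+1}-h_k|\le C2^{-k}$. Their limit $h$ is $\frac12$-H\"older, is constant on each hole, and takes the values $0$ and $1$.

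For all but countably many $s\in(0,1)$, the compact set $Z_s=h^{-1}(s)$ therefore lies in $Z$. It separates $\R^d$, so $\dim Z_s\ge d-1$ \cite[Chapter IV]{hw}.

\medskip\noindent{\it Step 3: the boundary map.}
Suppose that a Cayley graph of $\Gamma$ has a quasi-sphere packing $(P_v)$. For each edge, choose a common point of the two closures and adjoin it to both domains. Let $\Omega$ be the union of the enlarged sets. By Lemma~\ref{layouts}, they give a $d$-layout $(P'_w)$ in $(S^d,\chi)$ of the filling $H$ of $Z$. Each $P'_w$ is a connected subset of $\Omega$. Let $\delta'_w$ be its chordal diameter.

For $x\in Z$ with $\sum_j\delta'_{w_j(x)}<\infty$, let $f(x)\in S^d$ be the point to which the sets $P'_{w_j(x)}$ converge. It is a limit of points in distinct domains, so it lies in the closure of $\bigcup P_v$ but in no $P_v$.

Let $g:Z\to\R$ be H\"older. Apply \eqref{avg} to the sets of vertices of level $j$ within $a^{-j}$ of $g^{-1}(s)$, where $s$ is uniform in an interval containing $g(Z)$. For every nonnegative $\omega\in\ell^d(H)$ we get
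\begin{equation}\label{ae}
\sum_j\ \sup_{x\in g^{-1}(s)}\omega(w_j(x))<\infty\quad\text{for almost every }s .
\end{equation}
Take $\omega=|\nabla\phi|$, with $\phi$ given by Lemma~\ref{pole} for a point $y$. If $f(x)=y$, then $\phi(w_j(x))\to\infty$. Hence
\begin{equation}\label{null}
g(f^{-1}(y))\text{ has measure zero, for each }y\in S^d .
\end{equation}
With $g$ the distance from a point, this shows that no fibre of $f$ contains a nondegenerate continuum.

Now take $g=h$ and $\omega=\delta'$ in \eqref{ae}. For almost every $s$, the sets $P'_{w_j(x)}$ converge to $f(x)$ uniformly in $x\in Z_s$. The vertices $w_j(x)$ and $w_j(x')$ are equal or adjacent when $x,x'$ are within $a^{-j}$, so $f$ is continuous on $Z_s$. By \eqref{null}, for almost every $s$ the set $f(Z_s)$ misses $\infty$ and the countably many chosen contact points. It is then a nowhere dense subset of $\R^d$ disjoint from $\Omega$. From now on we consider only such $s$.

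\medskip\noindent{\it Step 4: almost no level set separates.}
Fix $U\in\mathcal U$, and let $H_U$ be the subgraph of $H$ spanned by the vertices with $P'_w\subset U$. If $x\in Z_s$ and $f(x)\in U$, then the path $(w_j(x))$ eventually stays in one component $J$ of $H_U$. By uniform convergence, this component is a locally constant function of $x\in Z_s\cap f^{-1}(U)$. So that set is partitioned into relatively open sets $O_s(J)$.

The set $F_s=f(O_s(J))$ is closed in $U$. The set $\Omega_J=\bigcup_{w\in J}P'_w$ is a connected subset of $U\setminus F_s$, and its closure contains $F_s$.

Suppose $U\setminus F_s$ is disconnected, and let $T$ be a component not containing $\Omega_J$. Then $T$ is open, it misses $\overline{\Omega_J}$, and $\partial T\cap U\subset F_s\subset\overline{\Omega_J}$. So $T$ is one of the countably many components of $U\setminus\overline{\Omega_J}$, a set that does not depend on $s$. For each such $T$, fix a point $y\in\partial T\cap U$. Every $s$ that gives rise to $T$ has $y\in f(Z_s)$. By \eqref{null}, these $s$ form a null set.

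There are only countably many pairs $(U,J)$. So for almost every $s$, the map $f:Z_s\to\R^d$ satisfies all the hypotheses of Lemma~\ref{top}. Thus $\dim Z_s\le d-2$, which contradicts Step 2. \ep

\section{Further problems}

Theorem~\ref{main}(b) leaves one case undecided. We have shown that both outcomes occur in it, but we have no criterion that tells them apart.

\begin{prob}
Among hyperbolic groups with $\dim\partial\Gamma=d-1$ and $\Confdim\partial\Gamma<d$, characterize those that can be quasi-sphere packed in $\R^d$.
\end{prob}

\begin{prob}
Does every finitely generated group that can be packed in some $\R^d$ admit a regular map into some real hyperbolic space?
\end{prob}

\begin{prob}
Section 6 uses the doubling property. Can every graph whose balls have at most $Cr^Q$ vertices be quasi-sphere packed in $\R^d$ when $d>\max(Q,2)$?
\end{prob}

\end{document}
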